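\documentclass[a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\bcs}{\mathbin{\natural}}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}

\numberwithin{equation}{section}

\begin{document}

\title[A Refined Quantum Invariant Detecting Exotic 2-Handlebodies]{A Refined Quantum Invariant Detecting Exotic 4-Dimensional 2-Handlebodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 We show that the spin refinement of a Witten--Reshetikhin--Turaev invariant detects exotic smooth structures on orientable $4$-dimensional $2$-handlebodies. We define a scalar invariant of suitable triples $(W,s,\varphi)$, where $W$ is a $2$-handlebody, $s$ is a spin structure, and $\varphi$ is a class in $H^1(W;\Z)$. It is obtained by evaluating the refined quantum $\fsl_2$ invariant at a root of unity of order $8$, which is equivalent to the Rochlin invariant, on a hypersurface dual to $\varphi$. We prove that a homeomorphism can change its sign. This yields two $2$-handlebodies with the homotopy type of $S^1 \vee S^2$, each with four $1$-handles and four $2$-handles, that are homeomorphic, but neither diffeomorphic nor smoothly $h$-cobordant. We also obtain arbitrarily large exotic families. The proofs use no gauge theory, Floer homology, or Khovanov homology.
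\end{abstract}

\maketitle

\section{Introduction}\label{S:introduction}

A \textit{$4$-dimensional $2$-handlebody} is a compact oriented smooth $4$-manifold built from one $0$-handle and finitely many handles of index $1$ and $2$. Two of them form an \textit{exotic pair} if they are homeomorphic and not diffeomorphic. Such pairs have been known since the work of Akbulut \cite{A91}. Because $2$-handlebodies are encoded by Kirby diagrams, they are natural targets for the methods that produce quantum invariants of links and $3$-manifolds, and one would like to know whether numerical quantum invariants can tell the members of an exotic pair apart.

Bobtcheva and Messia \cite{BM03} obtained invariants of $2$-handlebodies from unimodular ribbon Hopf algebras. Using the algebraic presentation of Bobtcheva and Piergallini \cite{BP12}, Beliakova and De Renzi promoted these invariants to braided monoidal functors \cite{BD21}. In \cite{BD22}, they computed the scalar invariant of small quantum $\fsl_2$ at a root of unity of order $2p$, with $p$ even. When $4$ divides $p$, it is, up to a signature correction, a sum of invariants of the boundary, one for each spin structure that extends to the interior, and there is a similar formula when $p \equiv 2 \pmod 4$. Hence it cannot see an exotic pair, and they ask for constructions that are more sensitive to $4$-dimensional topology.

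There are general reasons why this is difficult. Homeomorphic compact orientable smooth $4$-manifolds become diffeomorphic after connected sums with $S^2 \times S^2$ \cite{Go84}, and Reutter deduced that semisimple oriented field theories do not detect exotic structures \cite{R23}. In the non-orientable case, there are exotic pairs that survive such sums and are distinguished by classical invariants \cite{CS76,K84}, and field theories and state sums do see pairs of this kind \cite{RS22,H26}. For compact orientable manifolds, the published proofs that we know of rely on gauge theory, on Floer homology, or, since the work of Ren and Willis \cite{RW24}, on Khovanov homology.

In this paper, we show that a spin refinement of quantum $\fsl_2$ is enough, provided it is evaluated on a hypersurface instead of the boundary. We use the semisimple refinement $\tau$ of Kirby and Melvin \cite{KM91} for $p = 4$, which is an exponential of the Rochlin invariant, see Section~\ref{S:spin}. Let $W$ be a $2$-handlebody with a spin structure $s$ and a class $\varphi \in H^1(W;\Z)$. We assume that the intersection form of the infinite cyclic cover associated with $\varphi$ vanishes, and we impose two conditions on $\partial W$. Then $\varphi$ is dual to a hypersurface $Y$ bounded by spheres. If $\hat Y$ is obtained by capping them off, we prove in Theorem~\ref{T:invariant} that
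\[
 J(W,s,\varphi) = \tau(\hat Y,s)
\]
does not depend on $Y$.

Our main result is that $J$ is not a homeomorphism invariant. Starting from any triple $(U,s,\varphi)$ as above, we construct $2$-handlebodies $W_\gamma$, indexed by loops $\gamma$ in $\partial U$, that are all homeomorphic to each other and homotopy equivalent to $U \vee S^2$. In Theorem~\ref{T:sliding} we prove that
\[
 J(W_\gamma,s,\varphi) = (-1)^{\varphi(\gamma)} J(U,s,\varphi).
\]
For $U = S^1 \times D^3$, this gives two homeomorphic $2$-handlebodies $W_+$ and $W_-$ with the homotopy type of $S^1 \vee S^2$ satisfying
\[
 J(W_+,s,\varphi) = 1, \qquad J(W_-,s,\varphi) = -1
\]
for every spin structure $s$ and every generator $\varphi$. Thus they form an exotic pair, see Theorem~\ref{T:main}. They are not smoothly $h$-cobordant, so no cork twist relates them, and they remain exotic after any number of boundary connected sums with $S^2 \times D^2$. Other choices of $U$ give exotic pairs with fundamental group $G * \Z$ for every finitely presented group $G$, as well as families of $2^n$ pairwise exotic $2$-handlebodies for every $n$, see Corollaries~\ref{C:groups} and \ref{C:families}.

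The construction rests on a smooth $2$-handlebody $V \simeq S^2$ which, as a topological manifold, has Freedman's contractible filling of the Poincar\'e sphere as a boundary connected summand, see Proposition~\ref{P:splitting}. Sliding this non-smoothable summand along $\gamma$ is a homeomorphism, and it carries the Poincar\'e sphere across $Y$ a total of $\varphi(\gamma)$ times. The intersection form of $V$ is zero, and this is what keeps $J$ well-defined.

Several ingredients are classical. Rochlin invariants of hypersurfaces have long been used for $2$-knots and for manifolds with the homology of $S^1 \times S^3$ \cite{Ru83,RS05}. Scharlemann \cite{S76} used the Poincar\'e sphere to realize such an invariant on a homotopy $(S^1 \times S^3) \# (S^2 \times S^2)$, and Galvin \cite{Ga24} realized the closely related Casson--Sullivan invariant of homeomorphisms after stabilization by $S^2 \times S^2$. In those constructions, the hyperbolic summand of the intersection form prevents the Rochlin invariant from being an invariant of the manifold. The point of $V$ is to replace this summand with a single class of square zero. Modifying the boundary by a homology cobordism, in order to pass from a statement relative to the boundary to an absolute one, is an idea of Akbulut and Ruberman \cite{AR16}. We need only a simple version of it, going back to Livingston and Myers \cite{L81,M93}.

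We should also say what is not achieved here. The invariant $J$ is defined only under the assumptions above, and we do not realize it through a Hopf algebra as in \cite{BD21}. It is a diffeomorphism invariant, so it does not address the other question raised in \cite{BD22}, whether diffeomorphic $2$-handlebodies are always related by $2$-deformations.

\section{Spin invariants of punctured 3-manifolds}\label{S:spin}

In this section, we recall the $3$-dimensional invariant we need, and we study how it behaves when manifolds are cut along spheres. All manifolds are oriented, and they are smooth unless we call them topological.

Let $M$ be a closed, possibly disconnected, $3$-manifold with a spin structure $s$. Its \textit{Rochlin invariant} $\mu(M,s) \in \Z/16\Z$ is the signature of any compact spin $4$-manifold bounded by $(M,s)$. It is well-defined by Rochlin's theorem \cite{Ro52}, it is additive under disjoint union, and it changes sign with the orientation. The Poincar\'e sphere $P$ has a unique spin structure and bounds the $E_8$ plumbing, so
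\[
 \mu(P) = \mu(-P) = 8.
\]

When $4$ divides $p$, the $\fsl_2$ Witten--Reshetikhin--Turaev invariant at $q = e^{\pi i/p}$ is a sum of invariants indexed by spin structures \cite{KM91,B92}. For $p = 4$, Kirby and Melvin \cite[Sections~7 and 8]{KM91} identify the summands as
\begin{equation}\label{E:KM}
 \tau(M,s) = \zeta^{\mu(M,s)},
\end{equation}
where $\zeta$ is a primitive $16$th root of unity. Our proofs use only Equation~\eqref{E:KM}, which can be taken as a definition, and the equality $\zeta^8 = -1$.

A \textit{punctured $3$-manifold} is a compact, possibly disconnected, $3$-manifold $D$ whose boundary is a possibly empty union of spheres. We denote by $\hat D$ the closed manifold obtained by capping them off with balls. A spin structure on $D$ extends uniquely to $\hat D$, and we set $\mu(D) := \mu(\hat D)$. We omit the spin structure from the notation when it is induced by an ambient one.

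\begin{lemma}\label{L:cutting}
 If $D$ is a punctured spin $3$-manifold, and $D'$ is obtained by cutting $D$ along a sphere in its interior, then $\mu(D') = \mu(D)$.
\end{lemma}

\begin{proof}
 Attaching a $3$-handle to $\hat D \times [0,1]$ along the sphere gives a spin cobordism from $\hat D$ to $\hat D'$. Its second homology comes from $\hat D$, so its signature is zero.
\end{proof}

We say a closed connected spin $3$-manifold $M$ is \textit{neutral} if some finite union $\calS$ of disjoint spheres cuts it into pieces $N_1,\ldots,N_k$ such that every $\hat N_j$ is irreducible and satisfies $\mu(\hat N_j) = 0$. Here $S^3$ counts as irreducible. For instance, $S^1 \times S^2$ is neutral for both of its spin structures, and a connected sum of neutral manifolds is neutral.

We say a class $\varphi \in H^1(M;\Z)$ is \textit{spherical} if it is Poincar\'e dual to a possibly empty union of disjoint oriented spheres. For any space $X$ and any $\varphi \in H^1(X;\Z)$, we denote by $X^\varphi \to X$ the associated principal $\Z$-bundle.

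\begin{lemma}\label{L:neutral}
 Let $M$ be neutral, with pieces $N_1,\ldots,N_k$, and let $\varphi \in H^1(M;\Z)$ be spherical. Then $\varphi$ vanishes on every $N_j$, and $\mu(D) = 0$ for every punctured $3$-manifold $D$ embedded in $M^\varphi$.
\end{lemma}

\begin{proof}
 By compressing along innermost discs of $\calS$, we can make a union of spheres dual to $\varphi$ disjoint from $\calS$, without changing its homology class. A sphere in $N_j$ bounds a ball in $\hat N_j$, so it is homologous to a union of components of $\partial N_j$. Hence $\varphi$ is dual to a linear combination of components of $\calS$, and it vanishes on every $N_j$. It follows that the preimage $\tilde\calS$ of $\calS$ cuts $M^\varphi$ into copies of the spin manifolds $N_j$.

 Now put $\partial D$ in general position with respect to $\tilde\calS$. If they meet, choose a disc $\delta \subset \tilde\calS$ with $\delta \cap \partial D = \partial \delta$. If $\delta$ lies outside $D$, we add a neighborhood of $\delta$ to $D$, and this does not change $\hat D$. If $\delta$ lies inside $D$, we remove a neighborhood of $\delta$ from $D$. This amounts to cutting $\hat D$ along the sphere formed by $\delta$ and a disc in a capping ball, so it does not change $\mu(D)$, by Lemma~\ref{L:cutting}. In both cases $D$ remains a punctured $3$-manifold, and the number of intersection circles decreases. We can therefore assume that $\partial D$ misses $\tilde\calS$. After cutting along the components of $\tilde\calS$ contained in $D$, we can also assume that $D$ misses $\tilde\calS$.

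 It remains to consider a connected $D \subset N_j$. Every component of $\partial D$ bounds a ball in $\hat N_j$. If one of these balls contains $D$, then $\hat D \cong S^3$. Otherwise $\hat D \cong \hat N_j$ as spin manifolds. In both cases $\mu(D) = 0$.
\end{proof}

\section{Refined invariant}\label{S:invariant}

In this section, we define the invariant $J$. Let $W$ be a $2$-handlebody, let $s$ be a spin structure on $W$, and let $\varphi \in H^1(W;\Z)$. We say the triple $(W,s,\varphi)$ is \textit{admissible} if:
\begin{itemize}
 \item[(A1)] the intersection form on $H_2(W^\varphi;\Q)$ is identically zero;
 \item[(A2)] the restriction of $\varphi$ to $\partial W$ is spherical;
 \item[(A3)] $\partial W$ is neutral for the spin structure induced by $s$.
\end{itemize}
Notice that (A1) allows $H_2(W^\varphi;\Q)$ to be infinite-dimensional, as it will be in our examples.

A \textit{cut} of $(W,\varphi)$ is a hypersurface $Y = \theta^{-1}(0)$, where $\theta : W \to \R/\Z$ is a smooth map representing $\varphi$, where $0$ is a regular value of both $\theta$ and $\theta|_{\partial W}$, and where $\partial Y$ is a union of spheres. Condition (A2) guarantees that cuts exist. Indeed, a union of spheres dual to $\varphi|_{\partial W}$ defines a map $\partial W \to \R/\Z$, which extends to a representative of $\varphi$ by the homotopy extension property, and the extension can be made transverse to $0$.

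A map $\theta$ representing $\varphi$ lifts to a proper $\Z$-equivariant map $\tilde\theta : W^\varphi \to \R$, which is unique up to adding an integer. We identify $Y$ with $\tilde\theta^{-1}(0)$, and we give it the orientation and the spin structure it inherits as part of the boundary of $\{ \tilde\theta \leqs 0 \}$. Thus every cut is a punctured spin $3$-manifold.

Let $Y$ and $Y'$ be cuts defined by $\theta$ and $\theta'$. The difference $\tilde\theta - \tilde\theta'$ descends to $W$, so it is bounded, and we can choose the lifts so that $\tilde\theta' < \tilde\theta$ everywhere. Then
\begin{equation}\label{E:D}
 D := \{ x \in \partial W^\varphi \mid \tilde\theta'(x) \leqs 0 \leqs \tilde\theta(x) \}
\end{equation}
is a punctured $3$-manifold with boundary $\partial Y \sqcup \partial Y'$.

\begin{lemma}\label{L:comparison}
 If $(W,s,\varphi)$ satisfies {\rm (A1)}, then
 \[
  \mu(Y') = \mu(Y) - \mu(D).
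 \]
\end{lemma}

\begin{proof}
 The region $R = \{ \tilde\theta' \leqs 0 \leqs \tilde\theta \} \subset W^\varphi$ is a compact spin $4$-manifold, once corners are rounded. Intersection numbers in $R$ can be computed in $W^\varphi$, so the signature of $R$ is zero, and $\mu(\partial R) = 0$. Cutting $\partial R$ along the spheres of $\partial D$ gives $(-Y) \sqcup D \sqcup Y'$, and we conclude by Lemma~\ref{L:cutting}.
\end{proof}

\begin{theorem}\label{T:invariant}
 If $(W,s,\varphi)$ is admissible, and $Y$ is a cut of $(W,\varphi)$, then the scalar
 \[
  J(W,s,\varphi) := \tau(\hat Y,s)
 \]
 does not depend on $Y$. It is invariant under orientation-preserving diffeomorphisms of triples, and it is inverted when the orientation of $W$ is reversed.
\end{theorem}

\begin{proof}
 By (A2), (A3), and Lemma~\ref{L:neutral}, the manifold $D$ of Equation~\eqref{E:D} satisfies $\mu(D) = 0$. Hence any two cuts have the same Rochlin invariant, by Lemma~\ref{L:comparison}. Diffeomorphisms preserve admissibility and send cuts to cuts, and reversing the orientation of $W$ reverses that of $Y$.
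\end{proof}

In Appendix~\ref{A:diagrams} we explain how to obtain $J$ from a Kirby diagram without exhibiting a cut.

\begin{remark}\label{R:stabilization}
 Let $(W,s,\varphi)$ be admissible. Both $s$ and $\varphi$ extend uniquely to $W \bcs (S^2 \times D^2)$, and the resulting triple is again admissible. Since the sum can be performed away from a cut, it does not change $J$. On the other hand, a connected sum with $S^2 \times S^2$ always destroys (A1). This is why our results are compatible with \cite{Go84}.
\end{remark}

\section{Invariance under \texorpdfstring{$h$}{h}-cobordisms}\label{S:h-cobordisms}

In this section, we show that $J$ obstructs the existence of smooth $h$-cobordisms. Cobordisms between manifolds with boundary are always required to restrict to a product between the boundaries. An $h$-cobordism from $W$ to $W'$ transports a spin structure $s$ and a class $\varphi$ on $W$ to a spin structure $s'$ and a class $\varphi'$ on $W'$.

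\begin{proposition}\label{P:h-cobordism}
 Let $Z$ be a smooth $h$-cobordism between admissible triples $(W,s,\varphi)$ and $(W',s',\varphi')$. If $(W,\varphi)$ has a cut $Y$ with $H_1(Y;\Q) = 0$, then
 \[
  J(W,s,\varphi) = J(W',s',\varphi').
 \]
\end{proposition}

\begin{proof}
 Let $\theta$ be the map defining $Y$. We extend it as a product over $\partial W \times [0,1]$, and then over $Z$, in such a way that $0$ is a regular value on both $Z$ and $W'$. The preimage of $0$ is a compact spin $4$-manifold $T$, and $Y' = T \cap W'$ is a cut of $(W',\varphi')$. The boundary of $T$ is obtained by gluing $-Y$ to $Y'$ along spheres. By Lemma~\ref{L:cutting}, it is enough to show that the signature of $T$ is zero.

 We use rational coefficients, and we identify $T$ with $\tilde\theta^{-1}(0) \subset Z^\varphi$. Let us set
 \begin{align*}
  Z^\pm &:= \{ \pm\tilde\theta \geqs 0 \}, &
  W^\pm &:= Z^\pm \cap W^\varphi, &
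  K^\pm &:= \ker \bigl( H_2(T) \to H_2(Z^\pm,W^\pm) \bigr).
 \end{align*}
 Since $H_*(Z^\varphi,W^\varphi) = 0$, the Mayer--Vietoris sequence gives an isomorphism
 \[
  H_2(T,Y) \cong H_2(Z^+,W^+) \oplus H_2(Z^-,W^-).
 \]
 Since $H_1(Y) = 0$, the map $H_2(T) \to H_2(T,Y)$ is onto. Therefore
 \[
  H_2(T) = K^+ + K^-.
 \]

 We claim that $K^+$ is isotropic. Two classes $x,y \in K^+$ are homologous in $Z^+$ to classes $x',y' \in H_2(W^+)$. For a large integer $n$, these homologies take place in the compact $5$-manifold $Z_n = \tilde\theta^{-1}([0,n])$. Then $x-x'$ and $y-y'$ are classes in $H_2(\partial Z_n)$ that vanish in $H_2(Z_n)$, so their intersection number is zero. We can represent $x,y$ in the interior of $T$, and $x',y'$ in the interior of $W^+ \cap Z_n$, which are disjoint. Thus $x \cdot y = \pm x' \cdot y'$, and this is zero by (A1). The same argument applies to $K^-$.

 Finally, a symmetric bilinear form on a sum of two isotropic subspaces has signature zero. Indeed, modulo the radical, each of the two subspaces has dimension at most $\min(b^+,b^-)$, while together they span a space of dimension $b^+ + b^-$.
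\end{proof}

\section{A topological boundary connected sum}\label{S:splitting}

In this section, we construct the building blocks of our examples. We use two theorems of Freedman \cite{F82}, in the form given in \cite[Corollary~9.3C and Theorem~7.1A]{FQ90}:
\begin{enumerate}
 \item every integral homology $3$-sphere bounds a compact contractible topological $4$-manifold;
 \item every compact simply connected $5$-dimensional topological $h$-cobordism is homeomorphic to a product, by a homeomorphism extending the given product structure between the boundaries.
\end{enumerate}
We fix a compact contractible topological $4$-manifold $\Delta$ with $\partial \Delta = P$.

Let $B \subset P$ be a ball, and let $P_\circ$ be the complement of its interior. The proper normal subgroups of the binary icosahedral group $\pi_1(P)$ are central, so we can choose a knot $\kappa$ in the interior of $P_\circ$ that normally generates $\pi_1(P)$. We set
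\begin{equation}\label{E:V}
 V := (P_\circ \times [0,1]) \cup h,
\end{equation}
where $h$ is a $2$-handle attached along $\kappa \times \{ 1 \}$ with its Seifert framing. Since $P$ has Heegaard genus $2$, the manifold $V$ is a $2$-handlebody with two $1$-handles and three $2$-handles. It is simply connected and has the homology of $S^2$, so $V \simeq S^2$. A generator of $H_2(V;\Z)$ is the union of a Seifert surface of $\kappa$ with the core of $h$, and it has square zero. Hence $V$ has zero intersection form and a unique spin structure.

Let $M$ be the result of $0$-surgery on $\kappa \subset P$, and let $M_\circ$ be the complement in $M$ of the interior of $B$. We have
\begin{equation}\label{E:boundary_V}
 \partial V = (-P_\circ) \cup (\partial B \times [0,1]) \cup M_\circ = (-P) \# M.
\end{equation}
Since the signature of $V$ is zero, the induced spin structure satisfies
\begin{equation}\label{E:mu_M}
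 \mu(-P) + \mu(M) = 0.
\end{equation}

\begin{proposition}\label{P:splitting}
 There exist a compact topological $4$-manifold $F$ with $\partial F = M$ and a homeomorphism
 \[
  V \cong (-\Delta) \bcs F
 \]
 that restricts to the identification \eqref{E:boundary_V} on the boundary.
\end{proposition}

\begin{proof}
 Let us write $\partial(\Delta \times [0,1]) = A \cup A'$, where
 \begin{align*}
  A &:= P_\circ \times [0,1], &
  A' &:= (\Delta \times \{ 0 \}) \cup (B \times [0,1]) \cup (\Delta \times \{ 1 \}).
 \end{align*}
 Since $\partial A' = \partial A$, we can attach $h$ to $A'$. The result $V' := A' \cup h$ is a simply connected topological manifold with the same boundary as $V = A \cup h$. It is the boundary connected sum, along $B \times \{ 0 \}$, of $-\Delta$ and
 \[
  F := (B \times [0,1]) \cup (\Delta \times \{ 1 \}) \cup h.
 \]

 Let $Z$ be obtained from $V \times [0,1]$ by gluing $\Delta \times [0,1]$ to it, identifying $A$ with $A \times \{ 1 \} \subset V \times \{ 1 \}$. This is a topological cobordism from $V$ to $V'$ that is a product between the boundaries. It is simply connected by van Kampen's theorem. Both $A$ and $\Delta \times [0,1]$ are acyclic, so excision gives $H_*(Z,V;\Z) = 0$, and duality gives $H_*(Z,V';\Z) = 0$. As $V$ and $V'$ are simply connected, $Z$ is an $h$-cobordism, and the claim follows from Freedman's theorem.
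\end{proof}

By Equation~\eqref{E:mu_M}, both summands of $\partial V$ have Rochlin invariant $8$, so $\partial V$ is not neutral. We remedy this with the following well-known observation, compare with \cite{L81}.

\begin{lemma}\label{L:irreducible}
 To every $2$-handlebody $X$ we can attach one $1$-handle and one $2$-handle in such a way that the result $X^+$ has irreducible boundary, and the inclusion $X \subset X^+$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
 Attaching a $1$-handle gives $X \bcs (S^1 \times D^3)$. By a theorem of Myers \cite[Theorem~1.1]{M93}, together with Thurston's hyperbolization theorem \cite{T82}, every knot in a closed connected oriented $3$-manifold is homotopic to a knot whose complement is hyperbolic of finite volume. We apply this to $S^1 \times \{ \mathrm{pt} \} \subset \partial X \# (S^1 \times S^2)$, and we attach a $2$-handle along the resulting knot. It cancels the $1$-handle up to homotopy, whatever the framing. By Thurston's hyperbolic Dehn surgery theorem \cite{T82}, for all but finitely many framings the new boundary is hyperbolic, hence irreducible.
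\end{proof}

We fix such an enlargement $V^+$ of $V$, and we set $N := \partial V^+$. The manifold $V^+$ has a unique spin structure and zero intersection form. Therefore $\mu(N) = 0$ for the induced spin structure, and $N$ is neutral.

\section{Sliding formula and exotic 2-handlebodies}\label{S:exotic}

In this section, we slide the summand $-\Delta$ along loops, and we compute the effect on $J$.

Let $U$ be a $2$-handlebody. We form
\[
 X := U \bcs V
\]
using a ball $b \subset \partial U$ and a ball in $\partial B \times (0,1) \subset \partial V$. Then $\partial X$ is obtained from $\partial U$ by choosing two disjoint balls $b_P$ and $b_M$ in the interior of $b$, and replacing them with $-P_\circ$ and $M_\circ$ respectively. By general position, we can assume that the two additional handles of $V^+$ are attached away from the ball used to form the sum. Attaching them to $\partial X \times [0,1]$ gives a cobordism $C$ from $\partial X$ to $\partial U \# N$. It deformation retracts onto $\partial X$, and it is a product over $\partial U \smallsetminus b$.

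Let $\gamma$ be a loop in $\partial U \smallsetminus b_M$ based at the center of $b_P$. Every element of $\pi_1(U)$ is represented by such a loop, because $U$ is a $2$-handlebody. We choose a smooth isotopy $(g_t)_{t \in [0,1]}$ of $\partial U$ that starts at the identity, fixes a neighborhood of $b_M$, moves the center of $b_P$ along $\gamma$, and ends at a diffeomorphism $g_1$ that is the identity near $b_P$. Extending $g_1$ by the identity on $-P_\circ$ and $M_\circ$, we obtain a diffeomorphism $f_\gamma$ of $\partial X$. We set
\begin{equation}\label{E:W_gamma}
 W_\gamma := X \cup_{f_\gamma} C,
\end{equation}
where a point $x$ in the incoming boundary of $C$ is glued to $f_\gamma(x) \in \partial X$. This is a $2$-handlebody with three $1$-handles and four $2$-handles more than $U$, and the inclusion $X \subset W_\gamma$ is a homotopy equivalence. In particular, $W_\gamma \simeq U \vee S^2$, and restriction identifies spin structures and first cohomology classes of $W_\gamma$ with those of $U$. For the constant loop $1$ we use the constant isotopy, so that $W_1 = U \bcs V^+$.

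\begin{theorem}\label{T:sliding}
 For every loop $\gamma$, there is an orientation-preserving homeomorphism $W_1 \to W_\gamma$ that is a diffeomorphism near the boundary. If $(U,s,\varphi)$ is admissible, then so is $(W_\gamma,s,\varphi)$, and
 \begin{equation}\label{E:sliding}
  J(W_\gamma,s,\varphi) = (-1)^{\varphi(\gamma)} J(U,s,\varphi).
 \end{equation}
\end{theorem}

\begin{proof}
 We begin with the homeomorphism. By Proposition~\ref{P:splitting}, the topological manifold $X$ is the boundary connected sum of $U \bcs F$ and $-\Delta$ along the ball $b_P \subset \partial U \# M$. Since $(g_t)$ fixes a neighborhood of $b_M$, it defines an isotopy of $\partial U \# M = \partial(U \bcs F)$. Spreading this isotopy over a collar, we extend $g_1$ to a homeomorphism of $U \bcs F$. It is the identity on $b_P$, so it extends by the identity on $-\Delta$. We obtain a homeomorphism of $X$ that restricts to $f_\gamma$ on the boundary. Together with the identity of $C$, it defines a homeomorphism $W_1 \to W_\gamma$.

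 Next, let us check admissibility. The cover $X^\varphi$ is obtained from $U^\varphi$ by boundary connected sums with copies of $V$, so its intersection form is zero. Since $X^\varphi \subset W_\gamma^\varphi$ is a homotopy equivalence, (A1) holds for both $X$ and $W_\gamma$. Spin structures and first cohomology classes of $\partial X$ are determined by those they induce on the summand $\partial U \# M$, and there $g_1$ is isotopic to the identity. Hence $f_\gamma$ preserves all of them, and the restrictions of $s$ and $\varphi$ to $C$ do not depend on $\gamma$. It follows that $\partial W_\gamma$ is the connected sum of the neutral spin manifolds $\partial U$ and $N$, and that $\varphi$ is spherical on the former and zero on the latter. This proves (A2) and (A3).

 It remains to prove Equation~\eqref{E:sliding}. We choose a cut $Y$ of $(U,\varphi)$. After an isotopy of $Y$, and a homotopy of its defining map $\theta$ away from $Y$, we can assume that $\theta = 1/2$ near $b$. We extend $\theta$ by the constant $1/2$ on $V$, so that $Y$ is also a cut of $(X,\varphi)$. As $f_\gamma$ acts trivially on $H^1(\partial X;\Z)$, the map $\theta \circ f_\gamma^{-1} : \partial X \to \R/\Z$ extends to a map $\theta' : X \to \R/\Z$ that represents $\varphi$ and is transverse to $0$. It defines a second cut $Y'$ of $(X,\varphi)$, with boundary $f_\gamma(\partial Y)$. We can extend $\theta'$ to $W_\gamma$ by using $\theta$ on every level of $\partial X \times [0,1] \subset C$, and the constant $1/2$ on the two handles. This only adds a collar to $Y'$. Thus
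 \begin{align*}
  J(U,s,\varphi) &= \zeta^{\mu(Y)}, &
  J(W_\gamma,s,\varphi) &= \zeta^{\mu(Y')}.
 \end{align*}

 We compare $Y$ and $Y'$ by applying Lemma~\ref{L:comparison} to $X$. Both $\theta$ and $\theta'$ are constant on $-P_\circ$ and on $M_\circ$, so we can view their boundary values as maps on $\partial U$. Lifting the isotopy $(g_t)$, we obtain a lift $\tilde g_1$ of $g_1$ to $\partial U^\varphi$. On $\partial U^\varphi$ we have
 \[
  \tilde\theta' = \tilde\theta \circ \tilde g_1^{-1} - n
 \]
 for an integer $n$, which we can take as large as we like. Let us set
 \[
  D_0 := \{ x \in \partial U^\varphi \mid \tilde\theta'(x) \leqs 0 \leqs \tilde\theta(x) \}.
 \]
 This is a punctured $3$-manifold, and $\mu(D_0) = 0$ by Lemma~\ref{L:neutral}. The manifold $D \subset \partial X^\varphi$ of Equation~\eqref{E:D} is obtained from $D_0$ by replacing the lifts of $b_M$ and $b_P$ that it contains with copies of $M_\circ$ and $-P_\circ$.

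 Let us count these lifts. For every $k \in \Z$, there is exactly one lift $b_M^k$ of $b_M$, and one lift $b_P^k$ of $b_P$, on which $\tilde\theta = k + 1/2$. By construction,
 \begin{align*}
  \tilde g_1(b_M^k) &= b_M^k, &
  \tilde g_1(b_P^k) &= b_P^{k+\varphi(\gamma)}.
 \end{align*}
 Hence $D_0$ contains $b_M^k$ for $0 \leqs k < n$, it contains $b_P^k$ for $0 \leqs k < n + \varphi(\gamma)$, and it misses all other lifts. Lemma~\ref{L:cutting} and Equation~\eqref{E:mu_M} now give
 \[
  \mu(D) = \mu(D_0) + n \mu(M) + (n + \varphi(\gamma)) \mu(-P) = 8 \varphi(\gamma).
 \]
 Therefore $\mu(Y') = \mu(Y) - 8 \varphi(\gamma)$, and Equation~\eqref{E:sliding} follows from $\zeta^8 = -1$.
\end{proof}

\begin{theorem}\label{T:main}
 There exist homeomorphic spin $2$-handlebodies $W_+$ and $W_-$, each with four $1$-handles and four $2$-handles and homotopy equivalent to $S^1 \vee S^2$, such that
 \begin{equation}\label{E:main}
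  J(W_\pm,s,\varphi) = \pm 1
 \end{equation}
 for every spin structure $s$ and every generator $\varphi$ of $H^1(W_\pm;\Z)$. They are neither diffeomorphic nor smoothly $h$-cobordant, for any choice of orientations. The same holds after any number of boundary connected sums with $S^2 \times D^2$.
\end{theorem}

\begin{proof}
 Let $U = S^1 \times D^3$. For both spin structures $s$ and both generators $\varphi$, the triple $(U,s,\varphi)$ is admissible and has $\{ \mathrm{pt} \} \times D^3$ as a cut, so $J(U,s,\varphi) = 1$. We set $W_+ := W_1$ and $W_- := W_\gamma$, where $\gamma$ generates $\pi_1(U)$. Theorem~\ref{T:sliding} gives the homeomorphism and Equation~\eqref{E:main}. These values do not change when orientations are reversed. A diffeomorphism or an $h$-cobordism would match a pair $(s,\varphi)$ on $W_+$ with such a pair on $W_-$. The former is excluded by Theorem~\ref{T:invariant}, and the latter by Proposition~\ref{P:h-cobordism}, which applies because $W_+$ has a ball as a cut. By Remark~\ref{R:stabilization}, the same argument works after boundary connected sums with $S^2 \times D^2$.
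\end{proof}

\begin{remark}\label{R:consequences}
 The difference between $W_+$ and $W_-$ can be phrased in terms of Kirby diagrams. The manifold $W_+ = (S^1 \times D^3) \bcs V^+$ has a diagram in which a dotted unknot is split from all other components. No diagram of $W_-$ has this property, since the cocore of the corresponding $1$-handle would be a cut giving $J = 1$.

 Furthermore, $W_-$ cannot be obtained from $W_+$ by a cork twist, that is, by regluing a compact contractible smooth submanifold of its interior. Indeed, the twisted double of such a submanifold is a homotopy $4$-sphere, which bounds a smooth contractible $5$-manifold \cite{KeM63}, so a cork twist preserves the smooth $h$-cobordism class.
\end{remark}

\begin{corollary}\label{C:groups}
 For every spin $2$-handlebody $Q$ with zero intersection form, there is an exotic pair of $2$-handlebodies homotopy equivalent to $Q \vee S^1 \vee S^2$ that is distinguished by $J$. In particular, there is such a pair with fundamental group $G * \Z$ for every finitely presented group $G$.
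\end{corollary}

\begin{proof}
 By Lemma~\ref{L:irreducible}, we can assume that $\partial Q$ is irreducible. It is then neutral for every spin structure that extends over $Q$. Let $U = (S^1 \times D^3) \bcs Q$, let $\varphi_0$ be dual to $\{ \mathrm{pt} \} \times D^3$, and choose $\gamma$ with $\varphi_0(\gamma) = 1$. For every $s$, the triples $(U,s,\pm\varphi_0)$ are admissible with invariant $1$, so
 \begin{align*}
  J(W_1,s,\pm\varphi_0) &= 1, &
  J(W_\gamma,s,\pm\varphi_0) &= -1.
 \end{align*}
 It remains to see that a diffeomorphism would send $\varphi_0$ to $\pm\varphi_0$. The first cohomology of a $2$-handlebody injects into that of its boundary, which here is $(S^1 \times S^2) \# \partial Q \# N$. By Lemma~\ref{L:neutral}, spherical classes vanish on the last two summands. Hence $\pm\varphi_0$ are the only primitive classes satisfying (A2).

 For the last claim, we draw a Kirby diagram realizing a finite presentation of $G$, and we change framings and crossings between undotted components until all their framings and mutual linking numbers are zero. The resulting $2$-handlebody $Q$ is spin, has zero intersection form, and has fundamental group $G$.
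\end{proof}

\begin{corollary}\label{C:families}
 For every $n \geqs 1$, there are $2^n$ homeomorphic $2$-handlebodies that are pairwise distinguished by $J$, and hence pairwise not diffeomorphic.
\end{corollary}

\begin{proof}
 For $1 \leqs i \leqs n$, let $L_i$ be the lens space $L(16i+1,1)$. It has a unique spin structure, and up to orientation it bounds the linear plumbing of $16i$ spheres of square $-2$, so $\mu(L_i) = 0$. Let $U_i$ be the union of the handles of index at most $2$ in a handle decomposition of $S^1 \times L_i$ with a single $0$-handle and a single $4$-handle. We can view $U_i$ as the complement of a thin neighborhood of a connected graph transverse to $\{ \mathrm{pt} \} \times L_i$. We set $U = U_1 \bcs \ldots \bcs U_n$, and we let $\varphi_i \in H^1(U;\Z)$ be dual to the punctured lens space $(\{ \mathrm{pt} \} \times L_i) \cap U_i$.

 The boundary of $U$ is a connected sum of copies of $S^1 \times S^2$. The cover $U^{\varphi_i}$ is a boundary connected sum of submanifolds of $\R \times L_i$ and of the manifolds $S^1 \times L_j$, none of which has rational second homology. Thus $(U,s,\pm\varphi_i)$ is admissible for every $s$, with invariant $1$, and Theorem~\ref{T:sliding} gives
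 \[
  J(W_\gamma,s,\pm\varphi_i) = (-1)^{\varphi_i(\gamma)}.
 \]
 The group $\pi_1(W_\gamma) = \pi_1(U)$ is the free product of the groups $\Z \times \Z/(16i+1)\Z$, which are freely indecomposable, non-cyclic, and pairwise non-isomorphic. By Kurosh's theorem, every automorphism maps each factor onto a conjugate of itself, so it sends $\varphi_i$ to $\pm\varphi_i$. Therefore, the diffeomorphism type of $W_\gamma$ determines the parities of $\varphi_1(\gamma),\ldots,\varphi_n(\gamma)$, and all $2^n$ possibilities occur.
\end{proof}

\appendix

\section{Computing the invariant from a Kirby diagram}\label{A:diagrams}

In this appendix, we express $J$ in terms of $3$-manifolds obtained by surgery. Let $(W,s,\varphi)$ be admissible, with $\varphi$ primitive. A Kirby diagram of $W$ determines a handle decomposition of $W^\varphi$. If $E \subset W^\varphi$ is a finite connected subhandlebody, then a Kirby diagram of $E$, and hence a surgery presentation of $\partial E$, is assembled from finitely many lifts of the components of the original diagram.

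Let $S \subset \partial W$ be a union of spheres dual to $\varphi|_{\partial W}$. It is the preimage of $0$ under a map $\partial W \to \R/\Z$, and we let $\tilde S \subset \partial W^\varphi$ be the zero set of a lift of this map.

\begin{lemma}\label{L:diagram}
 For every sufficiently large $E$, the spheres $\tilde S$ lie in $\partial E$, and they divide it into two punctured $3$-manifolds $\partial_- E$ and $\partial_+ E$, lying on their negative and positive side respectively. Moreover,
 \[
  J(W,s,\varphi) = \tau \bigl( \widehat{\partial_+ E},s \bigr).
 \]
\end{lemma}

\begin{proof}
 Let $Y$ be a cut with $\partial Y = S$, defined by a map $\theta$ whose lift satisfies $\tilde\theta^{-1}(0) \cap \partial W^\varphi = \tilde S$. We take $E$ large enough to contain a neighborhood of the compact set $\tilde\theta^{-1}(0)$ in $W^\varphi$. Then $\tilde\theta^{-1}(0) \cap \partial E = \tilde S$, so $\tilde S$ divides $\partial E$ into the parts $\partial_\pm E = \partial E \cap \{ \pm\tilde\theta \geqs 0 \}$. The compact spin $4$-manifold $E \cap \{ \tilde\theta \geqs 0 \}$ has signature zero by (A1), and its boundary is the union of $-Y$ and $\partial_+ E$ along $\tilde S$. Lemma~\ref{L:cutting} gives $\mu(Y) = \mu(\partial_+ E)$.
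\end{proof}

\begin{thebibliography}{KeM63}

\bibitem[A91]{A91}
S. Akbulut, \textit{An exotic 4-manifold}, J. Differential Geom. \textbf{33} (1991), 357--361.

\bibitem[AR16]{AR16}
S. Akbulut, D. Ruberman, \textit{Absolutely exotic compact 4-manifolds}, Comment. Math. Helv. \textbf{91} (2016), 1--19.

\bibitem[BD21]{BD21}
A. Beliakova, M. De Renzi, \textit{Kerler--Lyubashenko functors on 4-dimensional 2-handlebodies}, arXiv:2105.02789.

\bibitem[BD22]{BD22}
A. Beliakova, M. De Renzi, \textit{Refined Bobtcheva--Messia invariants of 4-dimensional 2-handlebodies}, arXiv:2205.11385.

\bibitem[B92]{B92}
C. Blanchet, \textit{Invariants on three-manifolds with spin structure}, Comment. Math. Helv. \textbf{67} (1992), 406--427.

\bibitem[BM03]{BM03}
I. Bobtcheva, M. G. Messia, \textit{HKR-type invariants of 4-thickenings of 2-dimensional CW complexes}, Algebr. Geom. Topol. \textbf{3} (2003), 33--87.

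\bibitem[BP12]{BP12}
I. Bobtcheva, R. Piergallini, \textit{On 4-dimensional 2-handlebodies and 3-manifolds}, J. Knot Theory Ramifications \textbf{21} (2012), 1250110.

\bibitem[CS76]{CS76}
S. Cappell, J. Shaneson, \textit{Some new four-manifolds}, Ann. of Math. \textbf{104} (1976), 61--72.

\bibitem[F82]{F82}
M. Freedman, \textit{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem[FQ90]{FQ90}
M. Freedman, F. Quinn, \textit{Topology of 4-manifolds}, Princeton Math. Ser. \textbf{39}, Princeton University Press, 1990.

\bibitem[Ga24]{Ga24}
D. Galvin, \textit{The Casson--Sullivan invariant for homeomorphisms of 4-manifolds}, arXiv:2405.07928.

\bibitem[Go84]{Go84}
R. Gompf, \textit{Stable diffeomorphism of compact 4-manifolds}, Topology Appl. \textbf{18} (1984), 115--120.

\bibitem[H26]{H26}
G. H\"ohn, \textit{Exotic smooth structure detected by a four-dimensional state sum}, arXiv:2612.00066.

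\bibitem[KeM63]{KeM63}
M. Kervaire, J. Milnor, \textit{Groups of homotopy spheres: I}, Ann. of Math. \textbf{77} (1963), 504--537.

\bibitem[KM91]{KM91}
R. Kirby, P. Melvin, \textit{The 3-manifold invariants of Witten and Reshetikhin--Turaev for $\mathrm{sl}(2,\mathbf{C})$}, Invent. Math. \textbf{105} (1991), 473--545.

\bibitem[K84]{K84}
M. Kreck, \textit{Some closed 4-manifolds with exotic differentiable structure}, in Algebraic topology, Aarhus 1982, Lecture Notes in Math. \textbf{1051}, Springer, 1984, 246--262.

\bibitem[L81]{L81}
C. Livingston, \textit{Homology cobordisms of 3-manifolds, knot concordances, and prime knots}, Pacific J. Math. \textbf{94} (1981), 193--206.

\bibitem[M93]{M93}
R. Myers, \textit{Excellent 1-manifolds in compact 3-manifolds}, Topology Appl. \textbf{49} (1993), 115--127.

\bibitem[RW24]{RW24}
Q. Ren, M. Willis, \textit{Khovanov homology and exotic 4-manifolds}, arXiv:2402.10452.

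\bibitem[R23]{R23}
D. Reutter, \textit{Semisimple four-dimensional topological field theories cannot detect exotic smooth structure}, J. Topol. \textbf{16} (2023), 542--566.

\bibitem[RS22]{RS22}
D. Reutter, C. Schommer-Pries, \textit{Semisimple field theories detect stable diffeomorphism}, arXiv:2206.10031.

\bibitem[Ro52]{Ro52}
V. Rochlin, \textit{New results in the theory of four-dimensional manifolds}, Dokl. Akad. Nauk SSSR \textbf{84} (1952), 221--224.

\bibitem[Ru83]{Ru83}
D. Ruberman, \textit{Doubly slice knots and the Casson--Gordon invariants}, Trans. Amer. Math. Soc. \textbf{279} (1983), 569--588.

\bibitem[RS05]{RS05}
D. Ruberman, N. Saveliev, \textit{Casson-type invariants in dimension four}, in Geometry and topology of manifolds, Fields Inst. Commun. \textbf{47}, Amer. Math. Soc., 2005, 281--306.

\bibitem[S76]{S76}
M. Scharlemann, \textit{Constructing strange manifolds with the dodecahedral space}, Duke Math. J. \textbf{43} (1976), 33--40.

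\bibitem[T82]{T82}
W. Thurston, \textit{Three dimensional manifolds, Kleinian groups and hyperbolic geometry}, Bull. Amer. Math. Soc. \textbf{6} (1982), 357--381.

\end{thebibliography}

\end{document}
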